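\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Arithmetic transitions for the planar Maryland model]
{Two Arithmetic Transitions for the Planar Maryland Model,
and the Critical Energies on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Maryland model on $\Z^2$, with any coupling and any rationally
independent frequencies, we define explicit arithmetic indices
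$\beta^-(E)\le\beta^+(E)$. For almost every phase the spectrum is pure point
where $\beta^+<1$, purely singular continuous where $\beta^-<1<\beta^+$, and
purely absolutely continuous where $\beta^->1$. Localization for $\beta^+<1$
and singularity for $\beta^-<1$ hold for every phase. In particular, for a
dense set of frequencies and every coupling, the spectrum is almost surely
purely absolutely continuous. On $\Z$ we give a necessary and sufficient
condition for an energy to be an eigenvalue, for all parameters. It decides
the transition energies left open by Jitomirskaya and Liu.
\end{abstract}

\maketitle

\section{Introduction}

We study the operator on $\ell^2(\Z^d)$, $d=1,2$, given by
\begin{equation}
(H_{\lambda,\alpha,\theta}u)_n=\sum_{|m-n|=1}u_m
+\lambda\tan\pi(\theta+n\cdot\alpha)\,u_n .
\end{equation}
It is known as the Maryland model and goes back to Grempel, Fishman and Prange
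\cite{GFP}. Throughout, $\lambda>0$, the numbers $1,\alpha_1,\dots,\alpha_d$
are rationally independent, and $\theta\notin\frac12+\Z+\alpha\cdot\Z^d$.
The word ``all'' always refers to such parameters. We write $\|\cdot\|$ for the
distance to the integer lattice. With $w(x)=\sum_j2\cos2\pi x_j$, the
integrated density of states is
\[
k(E)=1-\frac1\pi\int_{\T^d}\arg(E+i\lambda-w(x))\,dx .
\]
It satisfies $k'>0$. The \emph{quantization condition} on an energy $E$ is
\begin{equation}\label{Q}
k(E)\in\theta-\tfrac12+\Z+\alpha\cdot\Z^d .
\end{equation}

For $d=1$ the Lyapunov exponent is $\gamma_\lambda(E)=-\ln|\varrho|$, where
$\varrho+\varrho^{-1}=E+i\lambda$ and $|\varrho|<1$. Let $q_j$ be the continued
fraction denominators of $\alpha$, and let
\[
\delta(\alpha,\theta)=\limsup_{j\to\infty}
q_j^{-1}\ln\big(q_{j+1}\|q_j(\theta-\tfrac12)\|\big).
\]
Jitomirskaya and Liu \cite{JL} proved that the spectrum is purely singular
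continuous on $\{\gamma_\lambda<\delta\}$ and pure point on
$\{\gamma_\lambda>\delta\}$. Their theorem is one-dimensional, and it does not
say whether the energies with $\gamma_\lambda=\delta$ are eigenvalues. We
address both points.

In the plane the Lyapunov exponent has to be replaced by a rate that depends on
the direction. For $n\in\R^2\setminus\{0\}$ put
$n_\pm=\big||n_1|\pm|n_2|\big|$ and $z=E+i\lambda$, and define
\begin{equation}\label{rate}
\begin{gathered}
\kappa_*=\Bigg(\frac{n_+^2+n_-^2+
\sqrt{(n_+^2-n_-^2)^2+64n_+^2n_-^2z^{-2}}}{2(1-16z^{-2})}\Bigg)^{1/2},\\
\gamma(E,n)=\sum_\pm\frac{n_\pm}2
\ln\Big|\frac{\kappa_*+n_\pm}{\kappa_*-n_\pm}\Big| .
\end{gathered}
\end{equation}
Both roots are taken with nonnegative real part. The function $\gamma$ is
positive and continuous, and $\gamma(E,tn)=|t|\gamma(E,n)$; see
Appendix~\ref{A}. Set
\begin{gather*}
\Omega_E(t)=\max\{-\ln\|n\cdot\alpha\|:\ n\in\Z^2\setminus\{0\},\
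\gamma(E,n)\le t\},\\
\beta^+(E)=\limsup_{t\to\infty}\frac{\Omega_E(t)}t,\qquad
\beta^-(E)=\liminf_{t\to\infty}\frac{\Omega_E(t)}t .
\end{gather*}
These are continuous functions from $\R$ to $[0,\infty]$. The first measures
the resonances that occur at infinitely many scales, and the second measures
those that occur at all large scales. Each of them governs a transition.

\begin{theorem}\label{main}
Let $d=2$. The following hold for all $\lambda$ and all $\alpha$.
\begin{enumerate}
\item For all $\theta$, the spectrum is pure point on $\{\beta^+<1\}$. The
eigenvalues in this set are exactly the solutions of \eqref{Q}, and the
eigenfunctions decay exponentially.
\item For all $\theta$, there is no absolutely continuous spectrum on
$\{\beta^-<1\}$.
\item For a.e.\ $\theta$, there are no eigenvalues in $\{\beta^+>1\}$.
\item For a.e.\ $\theta$, the spectrum is purely absolutely continuous on
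$\{\beta^->1\}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
Let $d=2$. For all $\alpha$, all $\lambda$ outside a countable set depending on
$\alpha$, and a.e.\ $\theta$,
\[
\sigma_{pp}=\overline{\{\beta^+<1\}},\qquad
\sigma_{sc}=\overline{\{\beta^-<1<\beta^+\}},\qquad
\sigma_{ac}=\overline{\{\beta^->1\}} .
\]
\end{corollary}

On the line, the unboundedness of the potential rules out absolutely
continuous spectrum \cite{SS}. In the plane the third regime does occur.

\begin{corollary}\label{cor2}
For each $A\in(0,\infty]$ there is a dense set of $\alpha\in\T^2$ with the
following property. For all $\lambda$ and a.e.\ $\theta$, the spectrum is
purely absolutely continuous on $\{E:\gamma_\lambda(|E|-2)<A\}$ and purely
singular continuous on $\{E:\gamma_\lambda(|E|-2)>A\}$. For $A=\infty$ it is
purely absolutely continuous on all of $\R$, however large $\lambda$ is.
\end{corollary}

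\begin{remark}
We make no assertion about individual energies with $\beta^+=1$ or
$\beta^-=1$, and none about $d\ge3$. Part (3) is false for all $\theta$ in
place of a.e.\ $\theta$; see Remark~\ref{exc}. We do not know whether
$\sigma_{ac}$ is the same for all $\theta$.
\end{remark}

Our second theorem completes the list of eigenvalues on the line.

\begin{theorem}\label{line}
Let $d=1$. For all $\lambda,\alpha,\theta$, an energy $E$ is an eigenvalue if
and only if it satisfies \eqref{Q} and
\begin{equation}\label{series}
\sum_j\Big(\frac{q_{j+1}}{q_j}\,\|q_j(\theta-\tfrac12)\|\,
e^{-\gamma_\lambda(E)q_j}\Big)^2<\infty .
\end{equation}
\end{theorem}

\begin{remark}
The series converges if $\gamma_\lambda(E)>\delta$ and diverges if
$\gamma_\lambda(E)<\delta$, in agreement with \cite{JL}. At the transition both
outcomes are possible. Take $E=\theta=0$, so that \eqref{Q} holds, and choose
$\alpha$ with all $q_j$ odd. Then $0$ is an eigenvalue if
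$q_{j+1}\asymp e^{\gamma_\lambda(0)q_j}$, and it is not one if
$q_{j+1}\asymp q_je^{\gamma_\lambda(0)q_j}$. In both cases
$\delta=\gamma_\lambda(0)$.
\end{remark}

Let us place these results among earlier ones. Localization on $\Z^d$ for
Diophantine $\alpha$ is due to Figotin and Pastur \cite{FP} and to Simon
\cite{Sim}; see also \cite{BLS}. Simon also found singular continuous spectrum
for Liouville frequencies. After \cite{JL}, Han, Jitomirskaya and Yang
\cite{HJY} obtained sharp decay bounds for the eigenfunctions on $\Z$, again
excluding the transition energies. The sharp frequency transition on $\Z$ is
now known for wide classes of monotone potentials \cite{JK,JLS}. For the almost
Mathieu operator, both behaviors at the transition were exhibited in
\cite{AJZ}. On $\Z^d$, the results for monotone potentials \cite{KPS,CSZ} prove
localization at large coupling and Diophantine frequencies, while absolutely
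continuous spectrum has been obtained for small bounded quasiperiodic
potentials \cite{Kr}. We know of no earlier sharp threshold for the planar
Maryland model, and of no earlier example of absolutely continuous spectrum for
it with rationally independent frequencies.

We use the Cayley transform of \cite{GFP,FP,Sim}, which leads to a weighted
translation of the torus. Part (1) then follows from the classical argument,
once the decay rate of the Fourier coefficients of the weight is known. Part
(2) combines a recurrence argument of \cite{JL} with an analysis of best
approximations. The frequencies in Corollary~\ref{cor2} are of the type
introduced by Yoccoz \cite{Yoc}. Fayad \cite{Fay} used them to construct mixing
flows, and Abdedou, Fayad and Kessi \cite{AFK} obtained Lebesgue spectrum for a
specially designed flow on $\T^5$. The idea of stretching Birkhoff sums in
alternating directions comes from these works.

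Most of our effort goes into part (4). Here the weight is prescribed, there are
only two directions, and we must reach the exact threshold. Stretching alone
does not suffice, because stationary points sweep through the whole torus when
one resonance hands over to the next. We estimate the square sum of the
correlations over these times, by showing that the level curves of an effective
Hamiltonian stay apart from their translates.

Section 2 contains the reduction to the torus. Parts (2) and (3) are proved in
\S3, part (1) and Theorem~\ref{line} in \S4, and part (4) in \S5. The
corollaries are derived in \S6. Two technical statements are proved in the
appendices.

\section{The Cayley transform}

Write $\e(t)=e^{2\pi it}$ and $(T_\alpha\varphi)(x)=\varphi(x+\alpha)$.
Positive constants $c,C$ may depend on $\lambda,E,\alpha$. The function
\[
f(x)=\tfrac1\pi\arg(E+i\lambda-w(x))-1+k(E)=\sum_{n\neq0}f_n\e(n\cdot x)
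\]
is real analytic and even, so the $f_n$ are real. Put
\[
U=U_E=\e(f)T_\alpha,\qquad S_m(x)=\sum_{l=0}^{m-1}f(x+l\alpha).
\]
Then $U^m=\e(S_m)T_{m\alpha}$, and
$\widehat S_m(n)=f_n\frac{\e(mn\cdot\alpha)-1}{\e(n\cdot\alpha)-1}$.

Identify a sequence $u$ with $\sum u_n\e(n\cdot x)$, and let
$V=\e(\theta)T_\alpha$. The potential becomes $i\lambda(1-V)(1+V)^{-1}$, and so
\begin{equation}\label{cay}
(H-z)(1+V)=(w-z+i\lambda)(1+Q_zV),\qquad
Q_z=\frac{z+i\lambda-w}{z-i\lambda-w}.
\end{equation}
For real $E$ we have $-Q_EV=\e(\theta+\frac12-k(E))U_E$. If $Hu=Eu$, then
$(1+V)^{-1}u=\frac12(1-i\lambda^{-1}(E-w))u$. Hence $Hu=Eu$ has a nonzero
polynomially bounded, square summable, or exponentially decaying solution
exactly when
\begin{equation}\label{eig}
U_E\varphi=\e\big(k(E)-\theta-\tfrac12\big)\varphi
\end{equation}
has a nonzero distributional, $L^2$, or analytic solution, respectively. By the
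Schnol--Berezanskii theorem \cite{Ber}, the spectral measures of $H$ are
carried by the energies of the first kind. We call these generalized
eigenvalues.

An $L^2$ eigenfunction $\varphi$ of $U$ has constant modulus by ergodicity, and
$\e(S_m)$ is a constant multiple of $\varphi/T_{m\alpha}\varphi$. Therefore
\begin{equation}\label{rig}
U\text{ has an eigenvalue}\quad\Longrightarrow\quad
\Big|\int\e(S_m)\Big|\to1\ \text{ as }\|m\alpha\|\to0 .
\end{equation}

\begin{lemma}\label{avg}
We have $\sigma(H)=\R$ for all $\theta$. A fixed Lebesgue null set has zero
spectral projection for a.e.\ $\theta$. If $U_E$ is purely absolutely
continuous for a.e.\ $E$ in a Borel set $B$, then $H$ is purely absolutely
continuous on $B$ for a.e.\ $\theta$.
\end{lemma}

\begin{proof}
Let $\mu_\theta$ be the spectral measure of the unit vector at the origin. That
of the unit vector at $n$ is $\mu_{\theta+n\cdot\alpha}$. For $\Im z<0$ we have
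$\sup|Q_z|<1$, and \eqref{cay} gives
\[
(H-z)^{-1}=\Big(1+\sum_{m\ge1}(1-Q_z)V(-Q_zV)^{m-1}\Big)(w-z+i\lambda)^{-1}.
\]
The $m$th term depends on $\theta$ only through the factor $\e(m\theta)$, and
it extends continuously to real $z=E$. Let $g_E=(w-E+i\lambda)^{-1}$. The
diagonal entry of this term at the origin is then
$-2i\lambda\langle(-Q_EV)^mg_E,g_E\rangle$ for $m\geq1$. For $m=0$ it has
imaginary part $-\lambda\|g_E\|_2^2$. Applying Stieltjes inversion to each
Fourier coefficient in $\theta$, we obtain
\[
\mu_\theta(dE)\,d\theta=\frac\lambda\pi\,\sigma_E(d\theta)\,dE,
\]
where $\sigma_E$ is the spectral measure of $g_E$ for the unitary operator
$\e(k(E)-\frac12)U_E^{-1}$. The second and third assertions follow, by
uniqueness of disintegration. Moreover, the average of $\mu_\theta$ has full
support. The resolvent is norm continuous in $\theta$, and the spectrum is
unchanged under $\theta\mapsto\theta+n\cdot\alpha$. So the spectrum does not
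depend on $\theta$, and it equals $\R$.
\end{proof}

The meaning of \eqref{rate} is explained by the next statement, which is proved
in Appendix~\ref{A}.

\begin{proposition}\label{coef}
Let $d=2$. For every $E$ we have $\ln|f_n|\le-\gamma(E,n)+o(|n|)$ as
$|n|\to\infty$. For a.e.\ $E$,
\begin{equation}\label{reg}
\ln|f_n|=-\gamma(E,n)+o(|n|).
\end{equation}
\end{proposition}

We call $E$ \emph{regular} if \eqref{reg} holds. When $E$ is fixed we write
$\gamma(n)$ for $\gamma(E,n)$. Note that $\gamma(n)\asymp|n|$.

\section{Singular continuous spectrum}

Here $d=2$. Parts (2) and (3) of Theorem~\ref{main} follow from
Lemma~\ref{avg}, Proposition~\ref{coef} and the next result.

\begin{theorem}\label{sc}
{\rm(i)} If $E$ is regular and $\beta^+(E)>1$, then $E$ is not an eigenvalue
for any $\theta$.

{\rm(ii)} For all $\theta$, the generalized eigenvalues in $\{\beta^-<1\}$ form
a Lebesgue null set.
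\end{theorem}

\begin{proof}[Proof of (i)]
We use the Remez inequality \cite[\S5.1]{BE}: a trigonometric polynomial of
degree $D$ on $\T$ that is bounded by $1$ outside a set of measure
$s\le\frac14$ is bounded everywhere by $e^{CDs}$.

There are $\eta>0$ and infinitely many $n$ with
$\|n\cdot\alpha\|\le e^{-\eta|n|}|f_n|$. We may assume $n_1\ne0$. Fix
$\delta>0$. The set $\{m:\|m\alpha\|\le\delta\}$ has bounded gaps, so it
contains some $m=e^{\eta|n|/2}/|f_n|+O_\delta(1)$. For large $n$ we have
$m\le e^{C|n|}$ and $|\widehat S_m(n)|\ge\frac12e^{\eta|n|/2}$. Also, $S_m$ is
uniformly within $o(1)$ of its Fourier truncation $S$ of degree $C|n|$.

Apply the Remez inequality first to
$x_2\mapsto\int\partial_1S\,\e(-n_1x_1)dx_1$, and then to $\partial_1S$ in the
variable $x_1$. It shows that $Y=\{|\partial_1S|\ge e^{\eta|n|/5}\}$ has
measure at least $c>0$, where $c$ does not depend on $\delta$ or $n$. Each
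horizontal circle meets $Y$ in $O(|n|)$ intervals on which $\partial_1S$ is
monotone. By van der Corput's lemma, $\int_Y\e(S)=o(1)$. Thus
$|\int\e(S_m)|\le1-c+o(1)$. Since $\delta$ is arbitrary, \eqref{rig} shows that
$U$ has no eigenvalue.
\end{proof}

For (ii), and again in \S5, we need a substitute for continued fractions. It
rests on the classical observation of Jarn\'ik that best approximations do not
stay in one plane.

\begin{lemma}\label{best}
Suppose $\beta^-(E)>0$. There are primitive vectors $(\nu_j,p_j)\in\Z^2\times\Z$
with $\ep_j=\nu_j\cdot\alpha-p_j\downarrow0$ such that the following hold, the
last three for large $j$.
\begin{enumerate}
\item[(a)] $\beta^-(E)=\liminf_j\ln(1/\ep_j)/\gamma(\nu_{j+1})$.
\item[(b)] $\|n\cdot\alpha\|\ge c\ep_j|\nu_{j+1}|^{-2}$ if $n\neq0$ and
$\gamma(n)<\gamma(\nu_{j+1})$.
\item[(c)] $e^{c|\nu_j|}\le\ep_{j-1}^{-1/2}\le|\nu_{j+1}|\le C\ln(1/\ep_j)$,
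and $\nu_j,\nu_{j+1}$ are linearly independent.
\item[(d)] $\|n\cdot\alpha\|\ge\ep_{j-1}^2$ if $|n|\le|\nu_j|^2$ and
$n\notin\Z\nu_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the successive jumps of $\Omega_E$ be caused by
$\mathbf n_i=(n_i,p_i')\in\Z^2\times\Z$, with
$\delta_i=n_i\cdot\alpha-p_i'=\|n_i\cdot\alpha\|$. These vectors are primitive
and pairwise nonproportional. Suppose $\mathbf n_i,\dots,\mathbf n_l$ lie in a
two-dimensional subspace. Express $\mathbf n_i$ through $\mathbf n_{l-1}$ and
$\mathbf n_l$ by Cramer's rule. This gives
\begin{equation}\label{cramer}
\delta_i\le C|n_i||n_l|\delta_{l-1}.
\end{equation}
Dirichlet's theorem gives $\delta_{l-1}\le C|n_l|^{-2}$, so \eqref{cramer}
fails for fixed $i$ and large $l$. Hence
$\mathbf n_{i-1},\mathbf n_i,\mathbf n_{i+1}$ are independent for infinitely
many $i$. Let $(\nu_j,p_j)$ list the corresponding $\mathbf n_i$.

All $\mathbf n_i$ between two successive members of this list lie in the plane
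that these two span, and successive planes differ. So any three successive
members are independent. Inequality \eqref{cramer} gives (b). Part (a) follows
from (b) and from $\Omega_E(t)\ge\ln(1/\ep_j)$ for $t\ge\gamma(\nu_j)$. The last
inequality in (c) follows from (a). The determinant of three successive members
gives $1\le C\ep_{j-1}|\nu_j||\nu_{j+1}|$, and the other two inequalities
follow. If $\nu_j,\nu_{j+1}$ were dependent, there would be an integer relation
$A\nu_j+B\nu_{j+1}=0$ with $|A|,|B|\le C|\nu_{j+1}|$. Then
$|Ap_j+Bp_{j+1}|\le C|\nu_{j+1}|\ep_j<1$, and the two members would be
proportional.

For (d), let $|n|\le|\nu_j|^2$ and $|n\cdot\alpha-p|<\ep_{j-1}^2$. The
determinant of $(n,p)$ and the members $j-1$ and $j$ is
$O(\ep_{j-1}|\nu_j|^3)$, so it vanishes. Thus
$D(n,p)=A(\nu_{j-1},p_{j-1})+B(\nu_j,p_j)$ with integers $D\ne0,A,B$ of size
$O(|\nu_j|^3)$. It follows that
$|A|\ep_{j-1}\le C|\nu_j|^3(\ep_{j-1}^2+\ep_j)<\ep_{j-1}$. So $A=0$, and
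$n\in\Z\nu_j$ by primitivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc}(ii)]
Fix $E_0$ with $\beta^-(E_0)<1$, and let $\gamma=\gamma(E_0,\cdot)$. We claim
that there are $\eta>0$, a sequence of $t\to\infty$, and integers $m=m(t)$ with
\begin{equation}\label{ret}
1\le m\le e^{(1-\eta)t},\qquad
\|m\alpha\|=o\Big(\min_{n\neq0,\ \gamma(n)<t}\|n\cdot\alpha\|\Big).
\end{equation}
If $\beta^-(E_0)=0$, take $t$ with $\Omega_{E_0}(t)\le t/8$. Dirichlet's theorem
gives $m\le e^{t/2}$ with $\|m\alpha\|\le Ce^{-t/4}$. Otherwise
Lemma~\ref{best}(a) gives $\eta>0$ and infinitely many $j$ with
$\ep_j\ge e^{-(1-2\eta)t}$, where $t=\gamma(\nu_{j+1})$. Let
$M=e^{(1-\eta)t}$. By (c), the points $m\alpha$ with $0\le m\le M$ lie within
$M\ep_{j+1}\le1/M$ of $\{x\in\T^2:\nu_{j+1}\cdot x\in\Z\}$. This is a union of
circles of total length $O(t)$. The pigeonhole principle gives $1\le m\le M$
with $\|m\alpha\|\le Ct/M$, and (b) yields \eqref{ret}.

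For $E$ near $E_0$ we have $\gamma(E,\cdot)\ge(1-\eta/2)\gamma$. Use
$|\widehat S_m(n)|\le o(1)|n||f_n|$ when $\gamma(n)<t$, and
$|\widehat S_m(n)|\le m|f_n|\le Ce^{-c|n|}$ otherwise. This shows that
$S_m\to0$ in $C^\infty$ along our sequence. Hence $U_E^m\varphi\to\varphi$ for
every distribution $\varphi$. As in \cite{JL}, equation \eqref{eig} now forces
$\e(m(k(E)-\theta-\frac12))\to1$ at every generalized eigenvalue near $E_0$.
Since $m\to\infty$ and $k'>0$, such energies form a null set by the
Riemann--Lebesgue lemma.
\end{proof}

\section{The pure point spectrum}

Put $\psi_n=f_n/(1-\e(n\cdot\alpha))$ for $n\ne0$. If
$\psi=\sum\psi_n\e(n\cdot x)$ belongs to $L^2$, then it is real and
\begin{equation}\label{conj}
U=\e(\psi)\,T_\alpha\,\e(-\psi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1)]
If $\beta^+(E)<1$, then $\psi$ is analytic by Proposition~\ref{coef}. The
eigendistributions of $T_\alpha$ are the multiples of characters. So
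\eqref{eig} has a nonzero distributional solution exactly when \eqref{Q} holds,
and that solution is analytic. Only countably many $E$ satisfy \eqref{Q}, so
the spectrum is pure point on $\{\beta^+<1\}$.
\end{proof}

\begin{remark}\label{exc}
Let $d=2$ and $E=0$. Then $f(x+(\frac12,\frac12))=-f(x)$, so $f_n=0$ when
$n_1=n_2$. Fix $\alpha_1+\alpha_2$ so well approximable that
$\beta^+\equiv\infty$. For a.e.\ $\alpha_1$ we have
$\|n\cdot\alpha\|\ge c|n|^{-3}$ whenever $n_1\ne n_2$. Then $\psi$ is analytic,
and $0$ is an eigenvalue for $\theta=0$.
\end{remark}

The use of lacunarity in the next proof is in the spirit of Herman \cite{Her}.

\begin{proof}[Proof of Theorem \ref{line}]
The factorization $z-w=\varrho^{-1}(1-\varrho\e(x))(1-\varrho\e(-x))$ gives the
known formula \cite{Sim}
\[
|f_n|=\frac{e^{-\gamma|n|}|\sin\pi nk(E)|}{\pi|n|},\qquad
\gamma=\gamma_\lambda(E).
\]
Call $n$ resonant if $\|n\alpha\|<1/(2|n|)$. By Legendre's theorem, a resonant
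$n$ has the form $\pm lq_j$ with $\|n\alpha\|=l\|q_j\alpha\|$. For such $n$ the
inequality $|\sin lt|\le l|\sin t|$ gives
\begin{equation}\label{harm}
|\psi_n|\le Ce^{-\gamma(l-1)q_j}|\psi_{q_j}|,\qquad
|\widehat S_m(n)|\le Ce^{-\gamma(l-1)q_j}|\widehat S_m(q_j)| .
\end{equation}
The nonresonant $\psi_n$ are absolutely summable. Hence $\psi\in L^2$ if and
only if $\sum_j(q_{j+1}f_{q_j})^2<\infty$. Under \eqref{Q} this is equivalent
to \eqref{series}, because then
$\|q_jk(E)\|=\|q_j(\theta-\frac12)\|+O(1/q_{j+1})$. If $\psi\in L^2$, then
\eqref{conj} shows that \eqref{eig} has a nonzero $L^2$ solution exactly when
\eqref{Q} holds. It remains to prove that $U$ has no eigenvalue when
$\psi\notin L^2$.

We first note that
\begin{equation}\label{L4}
\|S_m\|_4\le C\|S_m\|_2+o(1)\qquad\text{as }\|m\alpha\|\to0 .
\end{equation}
Indeed, the nonresonant part of $S_m$ tends to $0$ uniformly. The resonant
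terms with $l\ge2$ are uniformly bounded by $C\|S_m\|_2$, by \eqref{harm}. The
remaining frequencies are among the $\pm q_j$, and $q_{j+2}\ge2q_j$. So they
form two lacunary series, for which the $L^4$ and $L^2$ norms are comparable.

Assume $\psi\notin L^2$. The Ces\`aro mean in $m$ of $|\widehat S_m(n)|^2$ is
$2|\psi_n|^2$, so $\|S_m\|_2$ is unbounded. On the other hand
$\|S_{q_j}\|_2\to0$ by dominated convergence, since
$|\widehat S_{q_j}(n)|\le C|n||f_n|$. We also have
$\big|\|S_{m+m'}\|_2-\|S_m\|_2\big|\le\|S_{m'}\|_2$.

Fix a small $s>0$. The points $q_j\alpha$ and $q_{j+1}\alpha$ lie on opposite
sides of $0$ in $\T$. We can therefore go from $m=0$ to infinity, in steps
$q_j$ or $q_{j+1}$, keeping $\|m\alpha\|\le\|q_j\alpha\|$. Along the way
$\|S_m\|_2$ is unbounded, and each step changes it by $o(1)$ as $j\to\infty$.
So there are $m_j$ with $\|m_j\alpha\|\to0$ and $\|S_{m_j}\|_2\to s$. Since
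$\int S_m=0$, Taylor's formula and \eqref{L4} give
\[
\limsup_j\Big|\int\e(S_{m_j})\Big|\le1-2\pi^2s^2+Cs^3<1 .
\]
By \eqref{rig}, $U$ has no eigenvalue.
\end{proof}

\section{Absolutely continuous spectrum}

Let $d=2$. By Lemma~\ref{avg} and Proposition~\ref{coef}, part (4) of
Theorem~\ref{main} reduces to the following.

\begin{theorem}\label{ac}
If $E$ is regular and $\beta^-(E)>1$, then $U_E$ is purely absolutely
continuous.
\end{theorem}

We use the sequence of Lemma~\ref{best}. The index $j$ is always large, and
$o(1)$ refers to $j\to\infty$. Abbreviate
\[
\nu=\nu_j,\quad\nu'=\nu_{j+1},\quad\ep=\ep_j,\quad N=|\nu|,\quad R=\ln(1/\ep).
\]
By Lemma~\ref{best}(a) and \eqref{reg}, there is a fixed
$\eta\in(0,\frac1{10})$ with
\begin{equation}\label{margin}
\gamma(\nu')\le(1-4\eta)R,\qquad|f_{\nu'}|\ge\ep^{1-3\eta}.
\end{equation}

\begin{proposition}\label{two}
Let $\mathcal I$ be one of the intervals $[\ep_{j-1}^{-6},2\ep^{-1/2}]$ and
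$[\ep^{-1/2},2\ep^{-6}]$. There is a function $g:\T^2\to[0,1]$ with
\[
|\{g\ne1\}|\le\frac CN,\qquad
\sum_{m\in\mathcal I}|\langle U^mg,g\rangle|^2\le\frac1N .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ac}]
Let $\sigma_g$ be the spectral measure of $g$ for $U$. Then
$\|\sigma_1-\sigma_g\|\le2\|1-g\|_2$ in total variation. Let $D_T$ be a de la
Vall\'ee Poussin kernel: $\|D_T\|_1\le3$, $0\le\widehat D_T\le1$,
$\widehat D_T=1$ on $[-T,T]$, and $\widehat D_T=0$ outside $[-2T,2T]$. Let
$T<T'$ be successive terms of the sequence
$\dots,\ep_{j-1}^{-6},\ep_j^{-1/2},\ep_j^{-6},\dots$, and let $g$ correspond to
$[T,2T']$. Then
\[
\|\sigma_1*(D_{T'}-D_T)\|_1\le12\|1-g\|_2+\|\sigma_g*(D_{T'}-D_T)\|_2
\le CN^{-1/2}.
\]
This is summable in $j$ by Lemma~\ref{best}(c). So $\sigma_1*D_T$ converges in
$L^1$ along the sequence, and $\sigma_1$ is absolutely continuous. The spectral
measure of any character is a rotation of $\sigma_1$, and the characters span
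$L^2$.
\end{proof}

We now prove Proposition~\ref{two}. Fix a smooth $\chi:\R\to[0,1]$ that
vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$.

\subsection{The first interval}
Here one resonance dominates. We claim that
\[
S_m(x)=2mf_\nu\big(\cos2\pi\nu\cdot x+O_{C^2}(e^{-cN})\big).
\]
Indeed, $\widehat S_m(\pm\nu)=mf_\nu(1+O(\ep^{1/2}))$. For the higher multiples
of $\nu$, and for $|n|>N^2$, use $|\widehat S_m(n)|\le m|f_n|$ and \eqref{reg}.
By Lemma~\ref{best}(d), all other frequencies together contribute
$O(\ep_{j-1}^{-2})$. This is negligible, because
$m|f_\nu|\ge\ep_{j-1}^{-5}$ by \eqref{margin} for $j-1$.

Take $g=\chi(N\sin2\pi\nu\cdot x)$. One integration by parts in the direction
$\nu$ gives $|\langle U^mg,g\rangle|\le N^C/(m\ep_{j-1})$. The sum of the
squares is at most $N^C\ep_{j-1}^4\le1/N$.

\subsection{The second interval: reduction to a flow}
From now on $A\lesssim B$ means $|A|\le R^CB$. By Lemma~\ref{best}(c),
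$e^N\lesssim1$ and $|\nu'|\le CR$. A function is \emph{tame} if its derivatives
of each fixed order, including order zero, are $\lesssim1$. We shall use the
following fact, which comes from local Taylor expansion to order $CR$.

\smallskip
\noindent\textbf{(P)} Let $\varphi$ be real on an interval of length
$\lesssim1$. Suppose it is holomorphic and $\lesssim1$ in a neighborhood of
radius $\gtrsim1$ of that interval. Then the interval splits into $\lesssim1$
pieces, on each of which $\varphi$ is within $\ep^{10}$ of a monotone
polynomial. In particular, for $\delta\ge\ep^5$ the set
$\{|\varphi|\le\delta\}$ is covered by $\lesssim1$ intervals on which
$|\varphi|\le2\delta$.
\smallskip

Define $\alpha_0,v\in\mathbb Q^2$ by
\[
\nu\cdot\alpha_0=p_j,\quad\nu'\cdot\alpha_0=p_{j+1},\qquad
\nu\cdot v=1,\quad\nu'\cdot v=0,
\]
and let $q=|\det(\nu,\nu')|$. Then $q\alpha_0,qv\in\Z^2$ and $q,|v|\lesssim1$.
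Moreover
\[
\alpha=\alpha_0+\ep v+O(N\ep_{j+1}),\qquad\ep_{j+1}\le\exp(-c\ep^{-1/2}).
\]
Let $\Lambda=\{n\in\Z^2:n\cdot\alpha_0\in\Z\}$. Both $\nu$ and $\nu'$ are
primitive in $\Lambda$. Complete $\nu$ to a basis $\nu,\omega$ of $\Lambda$ with
$|\omega\cdot\nu|\le N^2/2$ and
\[
\nu'=s\nu+r\omega,\qquad r\ge1,\quad\gcd(r,s)=1 .
\]
Then $\omega\cdot v=-s/r$, so $r$ divides $q$. For $n\in\Lambda$ we have
$\|n\cdot\alpha\|\lesssim|n|\ep$. Lemma~\ref{best}(d) therefore gives
\begin{equation}\label{basis}
|\omega|>N^2,\qquad|k\nu+l\omega|\ge\tfrac12(|k|N+|l||\omega|)\quad(k,l\in\R).
\end{equation}

We split $f$ by means of two real trigonometric polynomials,
\[
F=\sum_{\substack{n\in\Lambda\\0<|n|\le R^2}}F_n\e(n\cdot x),\qquad
\psi^0=\sum_{\substack{n\notin\Lambda\\|n|\le R^2}}
\frac{f_n\e(n\cdot x)}{\e(n\cdot\alpha)-1},
\]
where $F_n=f_n/\int_0^1\e(t\ep\,n\cdot v)dt=f_n(1+O(\ep^{1/2}))$. In the second
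sum $\|n\cdot\alpha\|\ge1/(2q)$, so $\psi^0$ is tame. For $m\le2\ep^{-6}$ we have
\begin{equation}\label{flow}
S_m(x)=\psi^0(x+m\alpha)-\psi^0(x)+\int_0^mF(x+t\ep v)\,dt+O(\ep^{10}).
\end{equation}
The function $F$ is invariant under translation by $\alpha_0$ and by $rv$. The
next lemma says that other translations along $v$ move a typical level curve of
$F$ off itself. It is proved in Appendix~\ref{B}.

\begin{lemma}\label{level}
There is $C_1$ such that $|\partial_vF|\ge2R^{-C_1}$ outside a set of measure
$C/N$. There is also a tame $\chi_1:\R\to[0,1]$ with
$|\{\chi_1(F)\ne1\}|\le C/N$ and the following property. If
$X\in\operatorname{supp}\chi_1$ and $\operatorname{dist}(t,r\Z)\gtrsim1$, then
\[
\operatorname{length}\{x\in\T^2:\ F(x)=X,\ |F(x+tv)-X|\le\ep^{1-\eta}\}
\lesssim e^{-\sqrt R}.
\]
\end{lemma}

Take
\[
g=\chi_1(F)\,\chi(R^{C_1}\partial_vF)\,\chi(N\sin2\pi\nu'\cdot x).
\]
This function is tame and invariant under translation by $\alpha_0$, and
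$|\{g\ne1\}|\le C/N$.

We pass to the coordinates $u=\nu\cdot x$, $y=\nu'\cdot x$. Functions on $\T^2$
become $q$-periodic in $u$ and $y$, and $\partial_v=\partial_u$. Let
$\Psi(u,y)=\int_0^uF(u',y)du'$. Then
\[
\Psi(u+r,y)=\Psi(u,y)+r\bar F(y),\qquad\bar F(y)=\sum_lF_{l\nu'}\e(ly).
\]
By \eqref{reg}, $\bar F=2f_{\nu'}(\cos2\pi y+O(e^{-c|\nu'|}))$ for
$|\Im y|\le1$. Put $\varpi=r\bar F/\ep$. By \eqref{margin},
\begin{equation}\label{supp}
|\partial_uF|\gtrsim1,\qquad|\varpi'|\gtrsim\ep^{-3\eta}
\qquad\text{on }\operatorname{supp}g .
\end{equation}

Fix the residue of $m$ modulo $q$. Put $G_2=g\e(\psi^0)$ and
$G_1=G_2(\cdot+m\alpha_0)$. By \eqref{flow},
$\langle U^mg,g\rangle=q^{-2}I(m)+O(\ep^9)$, where
\[
I(t)=\iint_{[0,q]^2}G_1(u+\ep t,y)\overline{G_2(u,y)}\,
\e\Big(\frac{\Psi(u+\ep t,y)-\Psi(u,y)}\ep\Big)du\,dy .
\]
It suffices to prove, for all tame $q$-periodic $G_1,G_2$ supported in
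$\operatorname{supp}g$, that
\begin{equation}\label{goal}
\int_{\ep^{-1/2}}^\infty|I(t)|^2dt\lesssim e^{-\sqrt R}.
\end{equation}
Indeed, $I'$ has the same form as $I$, with $\ep\partial_uG_1+2\pi iFG_1$ in
place of $G_1$. Also $|I(m)|^2\le2\int_m^{m+1}(|I|^2+|I'|^2)$, and
$R^Ce^{-\sqrt R}=o(1/N)$.

\subsection{Proof of (\ref{goal})}
Let $\rho=R^{-C_2}$, with $C_2$ large. A tame partition of unity with
$\lesssim1$ elements reduces us to the following situation. Each $G_i$ is the
$q$-periodic extension of a function supported in a box $J_i\times Y$ of sides
at most $\rho$, and this box meets $\operatorname{supp}g$. From now on $G_i$
denotes the compactly supported function. We are free to translate $G_1$ in $u$
by a multiple of $r$. If $C_2$ is large, then $\partial_uF$ and $\varpi'$ vary
by less than ten percent in the complex $\rho^{1/4}$-neighborhood of each box.

Put $H_i=G_i\e(\Psi/\ep)$ and
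\[
h(t,y)=\int_\R H_1(u+\ep t,y)\overline{H_2(u,y)}\,du,\qquad
I_k(t)=\int_Y\e(k\varpi(y))h(t,y)\,dy .
\]
Then $I(t)$ is the sum of $I_k(t-kr/\ep)$ over an arithmetic progression of
integers $k$. The summands have disjoint supports.

The Fourier transform of $h$ in $t$ is
\[
\hat h(X,y)=\ep^{-1}B_1\overline{B_2},\qquad
B_i=\int G_i(u,y)\,\e\Big(\frac{\Psi(u,y)-Xu}\ep\Big)du .
\]
Let $u_i(X,y)$ be the root of $F(u,y)=X$ near $J_i$. It is holomorphic within
distance $\rho^{1/2}$ of the values taken by $(F,y)$ on the box. By
\eqref{supp} and stationary phase,
\begin{equation}\label{sp}
\hat h=\mathsf a\,\e(W/\ep)+O\Big(\frac{R^C\ep}{1+|X|}\Big),\qquad
W(X,y)=\int_{u_2}^{u_1}(F(u,y)-X)\,du .
\end{equation}
Here $\mathsf a(X,y)$ is a unimodular constant times
$G_1(u_1,y)\overline{G_2(u_2,y)}\,
|\partial_uF(u_1,y)\partial_uF(u_2,y)|^{-1/2}$.
It is tame, and it is zero unless $u_1\in J_1$ and $u_2\in J_2$. Note that
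\[
\partial_XW=-D,\qquad D(X,y)=u_1(X,y)-u_2(X,y).
\]

Parseval's identity in the variable $\varpi$ reads
\begin{equation}\label{pars}
\sum_{k\in\Z}\Big|\int_Y\e(k\varpi)\varphi\,dy\Big|^2
=\int_Y\sum_{y'}\frac{\varphi(y)\overline{\varphi(y')}}{|\varpi'(y')|}\,dy
\le C\|\varphi\|_\infty^2 .
\end{equation}
The inner sum runs over the $y'\in Y$ with $\varpi(y')-\varpi(y)\in\Z$. By
\eqref{pars} and Plancherel's theorem, the error term in \eqref{sp} contributes
$\lesssim\ep^2$ to $\sum_k\|I_k\|_2^2$. We discard it and consider two cases.

\smallskip
\emph{Case 1: $\operatorname{dist}(J_1-J_2,r\Z)<\rho$.} After translating
$G_1$, both $J_i$ lie in an interval of length $3\rho$. Then $u_1=u_2$ and
$W=0$. For $k\ne0$, integration by parts in $y$ gives
$\|I_k\|_2\lesssim\ep^{3\eta}/|k|$. For $k=0$, integration by parts in $X$ gives
$I_0(t)\lesssim1/|t|$. So the integral in \eqref{goal} is
$\lesssim\ep^{6\eta}+\ep^{1/2}$.

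\smallskip
\emph{Case 2: $\operatorname{dist}(J_1-J_2,r\Z)\ge\rho$.} By \eqref{pars},
$\sum_k\|I_k\|_2^2$ equals
\[
\int_Y\sum_{y'}\frac1{|\varpi'(y')|}\int
\mathsf a(X,y)\overline{\mathsf a(X,y')}\,
\e\Big(\frac{W(X,y)-W(X,y')}\ep\Big)dX\,dy .
\]
Apply (P) to $X\mapsto D(X,y)-D(X,y')$. The range of $X$ splits into
$\lesssim1$ intervals of two kinds. On the first kind this function is at most
$\ep^{1-\eta/2}$ in modulus. On the second it is within $\ep^{10}$ of a
monotone function of modulus at least $\frac12\ep^{1-\eta/2}$, and there the
integral is $\lesssim\ep^{\eta/2}$ by van der Corput's lemma. Hence
\begin{equation}\label{count}
\sum_k\|I_k\|_2^2\lesssim\ep^{\eta/2}+
\sup_{\mathsf a(X,y)\ne0}\ \sum_{y':\,|D(X,y')-D(X,y)|\le\ep^{1-\eta/2}}
\frac1{|\varpi'(y')|}.
\end{equation}

Fix $(X,y)$ with $\mathsf a(X,y)\ne0$, and let $t=D(X,y)$. Then
$X\in\operatorname{supp}\chi_1$ and $t\in J_1-J_2$. Let $y'$ be any point of
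$Y$ with $|D(X,y')-t|\le2\ep^{1-\eta/2}$. The point $x$ with coordinates
$(u_2(X,y'),y')$ satisfies $F(x)=X$ and $|F(x+tv)-X|\le\ep^{1-\eta}$. By
Lemma~\ref{level}, such $y'$ form a set of measure $\lesssim e^{-\sqrt R}$. By
(P), the points counted in \eqref{count} therefore lie in $\lesssim1$ intervals
of total length $\lesssim e^{-\sqrt R}$. Their spacing is comparable to
$1/|\varpi'|$. So the sum in \eqref{count} is
$\lesssim e^{-\sqrt R}+\ep^{3\eta}$. This proves \eqref{goal}, and with it
Proposition~\ref{two}. \qed

\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}

\begin{proof}[Proof of Corollary \ref{cor1}]
By \eqref{deriv} below, $\partial_\lambda\gamma(E,n)>0$ for $E\ne0$. By
compactness of the set of directions, each $\beta^\pm(E)$ is strictly
decreasing in $\lambda$ wherever it is finite and positive. So the sets
$\{E\ne0:\beta^+(E)=1\}$ are disjoint for different $\lambda$, and only
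countably many of them have positive measure. The same is true for $\beta^-$.
For the remaining $\lambda$ and a.e.\ $\theta$, Lemma~\ref{avg} shows that the
three open sets in the statement carry the spectral measures. Now use
Theorem~\ref{main} and $\sigma(H)=\R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $q_j$ and $q_j'$ be the denominators of $\alpha_1$ and $\alpha_2$. After
arbitrary initial segments, choose the partial quotients alternately so that
\[
\frac{\ln q_{j+1}}{q_j'}\to A,\qquad\frac{\ln q'_{j+1}}{q_{j+1}}\to A .
\]
This gives a dense set of $\alpha$. For $n=(1,0)$ or $(0,1)$ and $E\ge0$,
formula \eqref{rate} gives $\kappa_*^{-2}=1-4/z$. Then
$\varrho=(\kappa_*-1)/(\kappa_*+1)$ satisfies $\varrho+\varrho^{-1}=z-2$. Since
$\gamma$ is even in $E$, we get $\gamma(E,n)=\gamma_1:=\gamma_\lambda(|E|-2)$
for these $n$. The vectors $(q_j,0)$ and $(0,q_j')$ now show that
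$\beta^+=\infty$ and $\beta^-\ge A/\gamma_1$.

Conversely, let $n\neq0$ and $\gamma(E,n)<\gamma_1q_j'$, so that
$|n|\le Cq_j'$. If $n_1=0$, then $\|n\cdot\alpha\|\ge1/(2q_j')$. If $n_1\ne0$,
then for large $j$
\[
q_j'\|n\cdot\alpha\|\ge\|q_j'n_1\alpha_1\|-|n_2|\,\|q_j'\alpha_2\|
\ge\frac1{4q_{j+1}} .
\]
So $1,\alpha_1,\alpha_2$ are rationally independent, and $\beta^-=A/\gamma_1$.
Theorem~\ref{main} completes the proof.
\end{proof}

\appendix

\section{Proof of Proposition \ref{coef}}\label{A}

The number $\kappa_*$ in \eqref{rate} is a nonzero root of
\begin{equation}\label{quad}
(1-n_+^2\kappa^{-2})(1-n_-^2\kappa^{-2})=16z^{-2}.
\end{equation}
Since $z$ is not real, $\Re\kappa_*>0$ and $\kappa_*\ne n_\pm$. So
$0<\gamma<\infty$. Changing $E$ to $-E$ conjugates $\kappa_*$. The inner root
in \eqref{rate} can be ambiguous only at $E=0$, and there the two choices give
conjugate values of $\kappa_*$. Hence $\gamma$ is continuous in $(z,n)$ and
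even in $E$.

We have $f_n=\frac1\pi\Im K_n(E+i\lambda)$, where
\[
K_n(z)=\int\log(z-w(x))\cos(2\pi n\cdot x)\,dx .
\]
Since $K_n(-\bar z)=\pm\overline{K_n(z)}$, we consider
$\phi=\arg z\in(0,\pi/2)$, and return to $E=0$ at the end.

\smallskip\noindent\emph{An integral representation.}
Counting walks on $\Z^2$ gives
$K_n(z)=-\sum_{\kappa=n_+,n_++2,\dots}\mathsf c(\kappa)z^{-\kappa}$ for $|z|>4$,
where
\[
\mathsf c(\kappa)=\frac{\Gamma(\kappa+1)^2}
{\kappa\prod_t\Gamma(\frac{\kappa+t}2+1)} .
\]
Here and below $t$ runs over the four values $n_+,-n_+,n_-,-n_-$. For fixed $n$
we have $\mathsf c(\kappa)=O(4^{\Re\kappa}|\kappa|^{-2})$ at infinity in the
right half-plane. Also, $\mathsf c$ vanishes at the positive points among
$n_+-2,n_+-4,\dots$. By residues and analytic continuation in $z$,
\begin{equation}\label{MB}
K_n(z)=\frac12\int_{\kappa_0-i\infty}^{\kappa_0+i\infty}
\frac{\mathsf c(\kappa)z^{-\kappa}}{1-e^{-i\pi(\kappa-n_+)}}\,d\kappa,
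\qquad0<\kappa_0<n_+ .
\end{equation}
For $\Im\kappa<0$, the modulus of the integrand at $\bar\kappa$ is
$e^{-(\pi-2\phi)|\Im\kappa|}$ times its modulus at $\kappa$.

On the closed quadrant $\mathcal Q=\{\Re\kappa\ge0\ge\Im\kappa\}$, with
arguments in $[-\pi,0]$, put
\[
\Phi(\kappa)=2\kappa\log2\kappa-\tfrac12\sum_t(\kappa+t)\log(\kappa+t)
-\kappa\log z .
\]
In the interior,
$\Phi'=-\frac12\sum_\pm\log(1-n_\pm^2\kappa^{-2})-\log(z/4)$, so $\Phi'=0$ is
equivalent to \eqref{quad}. If $n_-\neq0$, the radicand $\mathsf d$ of the inner
root in \eqref{rate} has negative imaginary part, and
$\kappa_*^{-2}=(n_+^2+n_-^2-\sqrt{\mathsf d})/(2n_+^2n_-^2)$. If $n_-=0$, then
$\kappa_*^{-2}=(1-16z^{-2})/n_+^2$. In both cases $\Im\kappa_*^{-2}>0$ and the
root is simple. So $\kappa_*$ is a nondegenerate saddle inside $\mathcal Q$.
Computing $\Phi-\kappa\Phi'$ gives $\Re\Phi(\kappa_*)=-\gamma(E,n)$. Moreover
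$\frac d{dz}\Phi(\kappa_*)=-\kappa_*/z$, so
\begin{equation}\label{deriv}
\partial_E\Im\Phi(\kappa_*)=\partial_\lambda\gamma=-\Im(\kappa_*/z)>0 .
\end{equation}

\smallskip\noindent\emph{The contour.}
The downward derivative of $\Re\Phi$ is $\Im\Phi'$. It equals $-\phi$ on the
imaginary axis and on $(n_+,\infty)$, and it tends to $-\phi$ at infinity. It is
positive near each point of $(0,n_+)$. Consider the components of
$\mathcal V=\{\kappa\in\mathcal Q:\Re\Phi(\kappa)<\Re\Phi(\kappa_*)\}$.

A bounded component contains a local minimum of $\Re\Phi$. Such a minimum can
only lie in $(0,n_+]$, so the component meets $(0,n_+)$. An unbounded component
contains a vertical half-line. Since $\Re\Phi\to-\infty$ in vertical strips,
there is only one unbounded component.

The two descending sectors at $\kappa_*$ belong to different components.
Otherwise a loop in $\mathcal V\cup\{\kappa_*\}$ would enclose an ascending
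sector, contrary to the maximum principle. These two components do not both
meet $(0,n_+)$. Otherwise an arc in $\mathcal V\cup\{\kappa_*\}$ and a segment
of $(0,n_+)$ would enclose an ascending sector. The maximum of $\Re\Phi$ over
the enclosed region would then lie inside that segment, where $\Re\Phi$
increases downward.

It follows that some path runs from a point $\kappa_0\in(0,n_+)$, through the
interior of $\mathcal Q$, to a vertical half-line. It crosses $\kappa_*$ in the
direction of steepest descent, and otherwise lies in $\mathcal V$.

\smallskip\noindent\emph{Asymptotics.}
Deform \eqref{MB} to this path and its mirror image. By Stirling's formula,
together with the reflection formula near the real axis, the integrand is
$O((|n|+|\kappa|)^Ce^{\Re\Phi})$ on the path. Near $\kappa_*$ it is
$(\frac2\pi+o(1))e^{\Phi}\prod_t(\kappa+t)^{-1/2}$. The mirror image
contributes exponentially less. The function $\Phi$ is homogeneous of degree
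one in $(\kappa,n)$, and a small deformation of the rescaled path serves for
all nearby values of $(z,n_-/n_+)$. Laplace's method and compactness give
\[
|K_n(z)e^{-\Phi(\kappa_*)}|\asymp|n|^{-3/2}\qquad(|n|\to\infty),
\]
uniformly in the direction of $n$ and locally uniformly in the open first
quadrant.

This proves the upper bound for $E\ne0$. For $E=0$, apply the sub-mean value
inequality to $\ln|K_n|$ on small circles around $i\lambda$. Use that $K_n$ is
bounded there and that $\gamma$ is continuous.

Finally, Cauchy's estimate shows that the logarithmic derivative of
$K_ne^{-\Phi(\kappa_*)}$ is locally bounded. By \eqref{deriv},
$\partial_E\arg K_n\asymp|n|$ on each compact interval of positive energies. So
the part of this interval where $|\sin\arg K_n|\le|n|^{-3}$ has measure
$O(|n|^{-3})$. The Borel--Cantelli lemma gives \eqref{reg} for a.e.\ $E$. \qed

\section{Proof of Lemma \ref{level}}\label{B}

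We use Cartan's estimate \cite[Lecture 11]{Lev} in the following form. Let
$h\le0$ be subharmonic in $|\tau-\tau_0|<3\rho$, let $h(\tau_0)\ge-M$, and let
$0<\varkappa\le\frac12$. Then $h\ge-CM\ln(1/\varkappa)$ in
$|\tau-\tau_0|\le\rho$, outside discs whose diameters sum to at most
$\varkappa\rho$.

\begin{lemma}\label{strip}
Let $h\le0$ be subharmonic in $|\Im\tau|<L$, with period $p\ge1$ and
$L\ge10p$. Suppose $\sup_{|\Im\tau|\le1}h\ge-M$. Then
$h\ge-M(1+C_pL^{-1}\ln(1/\varkappa))$ on $[0,1]$, outside a set of measure
$\varkappa$.
\end{lemma}

\begin{proof}
We may assume that the supremum equals $-M$. The function
$t\mapsto\sup_{\Im\tau=t}h$ is convex, so $h\le-M(1-C_p/L)$ for
$|\Im\tau|\le4p$. Apply Cartan's estimate to $h+M(1-C_p/L)$, with $\rho=p$ and
with $\tau_0$ a point where the supremum is attained.
\end{proof}

\noindent\textbf{Step 1: the level curves.}
Regard $F$ as a function of $a=\nu\cdot x$ and $b=\omega\cdot x$. It is
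$1$-periodic in both. With $\varsigma=s/r$, translation by $tv$ becomes
$(a,b)\mapsto(a+t,b-\varsigma t)$. By \eqref{reg} and \eqref{basis} there is
$c_1>0$ such that, for every sufficiently small fixed $c_0>0$,
\begin{equation}\label{cos}
\frac{F(a,b)}{2f_\nu}=\cos2\pi a+O(e^{-c_1N}),\qquad
|\Im a|\le2c_0N,\quad|\Im b|\le3c_0|\omega| .
\end{equation}
Note that $|f_\nu|\ge e^{-CN}\gtrsim1$. In this domain $\partial_vF\lesssim1$,
and $\partial_vF$ has the Fourier coefficient $2\pi iF_\nu$. Apply
Lemma~\ref{strip}, with $\varkappa=1/N$, to the normalized logarithm of the
modulus of $b\mapsto\int\partial_vF\,\e(-a)da$. Then apply it to $\partial_vF$
in the variable $a$. This proves the first assertion of Lemma~\ref{level}.

Put $X(\tau)=2f_\nu\cos2\pi\tau$ and
\[
\mathcal D=\{\tau:\ |\Im\tau|\le c_0N,\ |\sin2\pi\tau|\ge e^{-c_0N}\}.
\]
Let $\tau$ lie near $\mathcal D$ and let $|\Im b|\le2c_0|\omega|$. By
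Rouch\'e's theorem, the equation $F(a,b)=X(\tau)$ has a unique root near $\tau$,
\[
a=A(\tau,b)=\tau+\xi(\tau,b),\qquad\xi(\tau,b)=\sum_l\xi_l(\tau)\e(lb).
\]
The function $\xi$ is holomorphic, $1$-periodic in both variables, and real for
real arguments. It is $o(1)$ together with its first two derivatives. For real
$\tau$ with $|\sin2\pi\tau|\ge1/N$, the level set $\{F=X(\tau)\}$ consists of
the graphs $a=A(\pm\tau,b)+\ell$, $\ell\in\Z$.

\begin{lemma}\label{holes}
Let $P$ be holomorphic near $\mathcal D$, with $|P|\le1$ and with a bounded
integer period. Suppose $\sup_{\Im\tau=1}|P|\ge e^{-M}$, where $M>0$. Then
$|P|\ge e^{-(1+o(1))M}$ on $[0,1]\cap\mathcal D$, outside a set of measure
$1/N$.
\end{lemma}

\begin{proof}
Let $h=\max\{\ln|P|+\frac{3M}{c_0N}\ln|\sin2\pi\tau|,\,-2M\}$. It equals $-2M$
near the boundaries of the holes of $\mathcal D$, so it extends subharmonically
across them. For $|\Im\tau|<\sqrt N$ we have $h\le CM/\sqrt N$. Apply
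Lemma~\ref{strip} to $h-CM/\sqrt N$, with $L=\sqrt N$ and $\varkappa=1/N$. At
real points where $h>-2M$ we have $\ln|P|\ge h$.
\end{proof}

\noindent\textbf{Step 2: the curves are not straight.}
Let $\gamma_0=\min_{k\in\R}\gamma(\omega+k\nu)$. Then
$\gamma_0\asymp|\omega|$ and $\gamma_0\le\gamma(\nu')/r$. Also
$\gamma\ge\gamma_0$ on $\Lambda\setminus\Z\nu$. We claim that
\begin{equation}\label{xi1}
\sup_{\Im\tau=t}|\xi_1(\tau)|\ge\exp\big(-\gamma_0(1+o(1)+C|t|/N)\big),
\qquad1\le|t|\le c_0N .
\end{equation}
Write $F=F^0(a)+\varphi(a,b)$ with $\varphi=\sum_{l\ne0}\varphi_l(a)\e(lb)$. If
$c_0$ is small, then $|\varphi|\le e^{-0.9\gamma_0}$ in the domain of
\eqref{cos}. Let $A_0(\tau)$ be the root of $F^0=X(\tau)$ near $\tau$. Then
$|(F^0)'(A_0)|=e^{O(N)}$, and Taylor's formula gives
\[
\xi_1(\tau)=-\frac{\varphi_1(A_0(\tau))}{(F^0)'(A_0(\tau))}
+O(e^{CN-1.8\gamma_0}).
\]
Since $N=o(|\omega|)$, there is an integer $k=O(|\omega|/N)$ with
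$\gamma(\omega+k\nu)=(1+o(1))\gamma_0$. Compute
$F_{\omega+k\nu}=\int\varphi_1(a)\e(-ka)da$ along the curve $a=A_0(\tau)$,
$\Im\tau=t$. By \eqref{reg}, $\varphi_1\circ A_0$ obeys the lower bound in
\eqref{xi1}. That bound exceeds $e^{-1.1\gamma_0}$ for small $c_0$, so
\eqref{xi1} follows.

\smallskip\noindent\textbf{Step 3: comparison with translates.}
A \emph{type} is a sign together with an integer $\ell$. For each type put
\[
\Delta_t(\tau,b)=A(\pm\tau,b-\varsigma t)+\ell-A(\tau,b)-t .
\]
This is the gap between the graph $A(\pm\tau,\cdot)+\ell$ and the translate by
$tv$ of the graph $A(\tau,\cdot)$. Its mean in $b$ is $t_*-t$, where
\[
t_*(\tau)=\pm\tau-\tau+\ell+\xi_0(\pm\tau)-\xi_0(\tau).
\]
Write $\Delta=\Delta_{t_*}$. It depends on $\ell$ only modulo $r$. The types
$(+,\ell)$ with $r\mid\ell$ are called trivial.

\smallskip
\emph{Claim.} There is a number
\begin{equation}\label{M}
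M\le\min\{(1-3\eta)R,\ C(|\omega|+\ln R)\}
\end{equation}
and, for each nontrivial type, a Fourier coefficient $P(\tau)$ of
$\Delta(\tau,\cdot)$, with the following property. Outside a single subset of
$[0,1]$ of measure $C/N$, all these functions satisfy $|P|\ge e^{-M}$.

\smallskip
We distinguish three cases. The large constant $C_0$ is fixed in Case 3.

\smallskip
\emph{Case 1: the sign is $+$.} Here $t_*=\ell$. The first Fourier coefficient
is $P=(\e(-\varsigma\ell)-1)\xi_1$, and $|P|\ge|\xi_1|/r$ because
$r\nmid\ell$. Apply Lemma~\ref{holes} to $\xi_1$, using \eqref{xi1}. We get
$M=(1+o(1))\gamma_0+\ln r$, which satisfies \eqref{M} by \eqref{margin}.

\smallskip
\emph{Case 2: the sign is $-$ and $|\nu'|\le C_0|\omega|$.} By \eqref{basis},
$r$ is bounded and $|s|=O(|\omega|/N)$. The proof of Lemma~\ref{holes} uses
only the part of $\mathcal D$ with $|\Im\tau|\le\sqrt N$. On this part, and for
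$|\Im b|\le c_0|\omega|$, the function $\Delta$ is holomorphic, bounded by $1$,
and $r$-periodic in $\tau$.

We show that $\Delta$ controls the coefficient $F_{\nu'}$. For a periodic
analytic function $B(b)$ set
\[
\Xi[B]=\frac1{2\pi ir}\int_0^1\e(-sB(b)-rb)B'(b)\,db .
\]
Integration by parts shows that the derivative of $\Xi$ in a direction $\dot B$
is $\int_0^1\e(-sB-rb)\dot B\,db$. A shift of contour shows that $\Xi$ is
unchanged when $B(b)$ is replaced by $B(b-\varsigma t)+\ell-t$. Let
$\Xi(\tau)=\Xi[A(\tau,\cdot)]$, a $1$-periodic function. Then
$\Xi(-\tau)=\Xi[A(\tau,\cdot)+\Delta(\tau,\cdot)]$, and hence
\[
|\Xi(-\tau)-\Xi(\tau)|\le e^{C|s|}\max_{b\in\R}|\Delta(\tau,b)|
\qquad(\Im\tau=1).
\]
Substitute $a=A(\tau,b)$ in $F_{\nu'}=\iint F\,\e(-sa-rb)\,da\,db$, with $\tau$
running over a period of either line $\Im\tau=\pm1$. This gives
$F_{\nu'}=\int X\Xi'd\tau=-\int X'\Xi\,d\tau$ on each line. Since $X'$ is odd,
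the sum of the two identities is
\[
2F_{\nu'}=\int_i^{i+1}X'(\tau)\big(\Xi(-\tau)-\Xi(\tau)\big)d\tau .
\]
As $s=o(|\nu'|)$, there is $\tau$ with $\Im\tau=1$ and
$\max_b|\Delta(\tau,b)|\ge e^{-(1+o(1))\gamma(\nu')}$. The Fourier coefficients
of index beyond $CR$ contribute less than $\ep^2$. So one coefficient $P$
satisfies $|P(\tau)|\gtrsim e^{-(1+o(1))\gamma(\nu')}$. Apply
Lemma~\ref{holes} to each of the boundedly many types. We get
$M=(1+o(1))\gamma(\nu')+C\ln R$, which satisfies \eqref{M}.

\smallskip
\emph{Case 3: the sign is $-$ and $|\nu'|>C_0|\omega|$.} The constants $C$ in
this case do not depend on $C_0$. Take the first Fourier coefficient,
$P=\xi_1(-\tau)\e(-\varsigma t_*)-\xi_1(\tau)$, and put
\[
\Theta=\log\frac{\xi_1(-\tau)\e(-\varsigma t_*(\tau))}{\xi_1(\tau)},\qquad
Z=\xi_1(\tau)\xi_1(-\tau)\Theta'(\tau).
\]
The function $Z$ is holomorphic and $\lesssim1$ near $\mathcal D$. It is
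$1$-periodic and does not depend on $\ell$.

Let $L=c_0N/10$. Apply Cartan's estimate to $\ln|\xi_1(\tau)|$ and to
$\ln|\xi_1(-\tau)|$, using \eqref{xi1} with $t=\pm4L$. In the square of side $L$
centered at $4iL$ we obtain $|\xi_1(\pm\tau)|\ge e^{-C|\omega|}$, outside discs
of total diameter at most $L/2$. Some horizontal segment and some vertical
segment, each of length $L$, avoid these discs.

Along a horizontal segment of length one, $\Theta$ changes by an element of
$2\pi i(2\varsigma+\Z)$. If $r\ge3$, this change has modulus at least $1/r$. If
$r\le2$, then $|\varsigma|N\ge\frac12(C_0-2)|\omega|$. In that case
$\Re\Theta$ changes along the vertical segment by at least
$|\varsigma|L-C|\omega|$, which exceeds $1$ for large $C_0$. Either way,
$|Z|\gtrsim e^{-C|\omega|}$ somewhere in the square.

By the three lines theorem on $1\le\Im\tau\le10L$, a bound of the same form
holds somewhere on $\Im\tau=1$. Lemma~\ref{holes}, applied to $R^{-C}Z$, now
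gives $|Z|\ge\delta:=e^{-C|\omega|}R^{-C_3}$ on $[0,1]\cap\mathcal D$, outside a
set of measure $1/N$. We are free to increase $C_3$.

For real $\tau$ we have $|Z|=|P'\xi_1-P\xi_1'|\le|P|+|P'|$, and $P''\lesssim1$.
Cut $[0,1]\cap\mathcal D$ into $\lesssim1/\delta$ intervals on which $P'$
varies by at most $\delta/4$. Suppose one of them contains a point with
$|Z|\ge\delta$ and $|P|\le\delta^3$. Then $|P'|\ge\delta/2$ at that point, so
$\{|P|\le\delta^3\}$ meets the interval in measure $O(\delta^2)$. The union over
$\ell$ modulo $r$ of the sets $\{|Z|\ge\delta,\ |P|\le\delta^3\}$ thus has
measure $\lesssim\delta$. This is at most $1/N$ if $C_3$ is large. So we may
take $M=3\ln(1/\delta)\le C(|\omega|+\ln R)$. Since $|\omega|\le CR/C_0$, we
have $M\le R/2$ for large $C_0$. The claim is proved.

\smallskip\noindent\textbf{Step 4: conclusion.}
Apply (P) to the at most $2r$ functions $P(\tau)\overline{P(\bar\tau)}$. We
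obtain a union $\mathcal G\subset[0,\frac12]$ of $\lesssim1$ intervals, of
measure at least $\frac12-C/N$, with two properties. On $\mathcal G$ we have
$|\sin2\pi\tau|\ge1/N$. And for $\tau\in\mathcal G$, every $P$ has modulus at
least $\frac12e^{-M}$ at both $\tau$ and $1-\tau$.

Choose a tame cutoff supported in $\mathcal G$ that equals $1$ on $\mathcal G$
outside a set of measure $1/N$. Transfer it to the variable $X=X(\tau)$, and
call the result $\chi_1$. It is tame because $|X'|\gtrsim1$ on $\mathcal G$.
The map $x\mapsto(a,b)$ preserves Haar measure, and $|\partial_\tau\xi|\le1/N$.
Hence $|\{\chi_1(F)\ne1\}|\le C/N$.

Let $X\in\operatorname{supp}\chi_1$ and $\operatorname{dist}(t,r\Z)\gtrsim1$.
Modulo $1$, the level set $\{F=X\}$ consists of two graphs $a=A(\tau,b)$, with
$\tau$ or $1-\tau$ in $\mathcal G$. Fix one of them. By \eqref{cos}, if a point
$x$ on it satisfies $|F(x+tv)-X|\le\ep^{1-\eta}$, then
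\begin{equation}\label{close}
\Delta_t(\tau,b)\lesssim\ep^{1-\eta}
\end{equation}
for one of the boundedly many types with $|t-t_*|\le1$.

For a nontrivial type we have
$\max_b|\Delta_t-\Delta|\lesssim|t-t_*|\le\max_b|\Delta_t|$. So the claim gives
$\max_b|\Delta_t|\gtrsim e^{-M}$. For a trivial type,
$\max_b|\Delta_t|\ge|t-\ell|\gtrsim1$. In both cases $|\Delta_t|\le2$ for
$|\Im b|\le c_0|\omega|$. Apply Lemma~\ref{strip} in the variable $b$, with
$\varkappa=e^{-\sqrt R}$. By \eqref{M}, outside a set of $b$ of measure
$e^{-\sqrt R}$,
\[
\ln|\Delta_t|\ge-(M+C\ln R)\Big(1+\frac{C\sqrt R}{|\omega|}\Big)
\ge-(1-3\eta)R-C\sqrt R\ln R .
\]
This excludes \eqref{close}. Returning from $(a,b)$ to $x$ changes lengths by a
factor $\lesssim1$. Lemma~\ref{level} follows. \qed

\end{document}
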